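\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathrm i}
\newcommand{\E}{\mathrm e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ve}{V_{\rm eff}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\title[Minimal mass blow-up on manifolds]{Minimal mass blow-up for the magnetic nonlinear Schr\"odinger equation on a Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

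\begin{document}

\begin{abstract}
We study blow-up at the ground state mass for the mass-critical Schr\"odinger equation on a Riemannian manifold. Earlier constructions need a flat, symmetric or asymptotically Euclidean metric, and Banica, Carles and Duyckaerts left open the case of curved compact surfaces. We show that minimal mass blow-up occurs at every point of every closed manifold, for arbitrary smooth electric and magnetic potentials. The scalar curvature acts as an additional electric potential and governs where blow-up is possible at a given energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the mass-critical magnetic Schr\"odinger equation
\begin{equation}\label{nls}
\I\partial_tu=Hu-|u|^{p-1}u,\qquad H=(\I\nabla+A)^2+V,\qquad p=1+\frac4N,
\end{equation}
on a Riemannian manifold $(M,g)$ of dimension $N\ge2$. The manifold is either closed, or complete with bounded geometry. The magnetic potential $A$ is a real one-form, the electric potential $V$ is a real function, and both are smooth and bounded. The magnetic field is $B=(\partial_jA_k-\partial_kA_j)$. For $N=2$ the equation is cubic and models an attractive condensate on a curved surface.

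A \emph{solution} on an interval $J$ is a function $u\in L^\infty_{\rm loc}(J;H^1)\cap W^{1,\infty}_{\rm loc}(J;H^{-1})$ satisfying \eqref{nls}. Its mass $\|u(t)\|_{L^2}^2$ is constant. The energy is
\[
E(u)=\int_M|(\I\nabla+A)u|^2+V|u|^2-\frac2{p+1}|u|^{p+1}.
\]
If $N=2$, a solution is determined by its value at one time, is continuous in $H^1$ and conserves $E$. This follows from $\|v\|_{L^q}\le C\sqrt q\,\|v\|_{H^1}$ by the classical argument in \cite[Sections 3.3 and 3.6]{Ca}. We say that a solution on $(0,t_0]$ \emph{blows up} if $\limsup_{t\downarrow0}\|\nabla u(t)\|_{L^2}=\infty$. The change $(t,u,A)\to(-t,\bar u,-A)$ turns this into blow-up forward in time.

Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^p=0$ in $\R^N$, and put $m_*=\|Q\|_{L^2}^2$. For the free equation in $\R^N$, Weinstein \cite{W83} proved that no solution of mass below $m_*$ blows up. At mass $m_*$ the pseudo-conformal symmetry gives explicit blow-up solutions, and Merle \cite{Me93} proved that there are no others. Without this symmetry, even existence is delicate. It was obtained for electric potentials by Banica, Carles and Duyckaerts \cite{BCD} and by Matsui \cite{Mat}, for an inhomogeneous nonlinearity by Rapha\"el and Szeftel \cite{RS}, who also proved uniqueness, and for a double power by Le Coz, Martel and Rapha\"el \cite{LMR}.

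Much less is known when the geometry changes. On plane domains and flat tori one can truncate the explicit solution, see Burq, G\'erard and Tzvetkov \cite{BGT}, and Banica \cite{Ba} bounded the blow-up rate on plane domains from below. In \cite{BCD}, radial solutions are constructed on certain non-compact surfaces of revolution whose curvature vanishes at the pole. The authors write there that ``the case of non-flat compact surfaces, even with strong symmetry assumptions, is also completely open''. Boulenger's thesis \cite{Bo} adapts \cite{RS} to asymptotically Euclidean metrics on the plane. It gives existence and uniqueness under geometric conditions and points out the role of the curvature at the blow-up point. We know of no result on the round sphere, or for curved metrics in dimension $N\ge3$.

Our purpose is to solve the existence problem with no condition on the geometry near the blow-up point. Let $\Sc$ be the scalar curvature, and define the effective potential
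\[
\Ve=V-\kappa\Sc,\qquad \kappa=\frac1{N(N+2)m_*}\int_{\R^N}|y|^2|\nabla Q|^2\,dy .
\]

\begin{theorem}\label{t1}
Let $x_0\in M$, $\xi\in T_{x_0}M$ and $\omega>0$. Then \eqref{nls} has a solution $u$ of mass $m_*$ on some interval $(0,t_0]$ such that
\begin{equation}\label{rate}
\lim_{t\downarrow0}t\|\nabla u(t)\|_{L^2}=\frac{\|\nabla Q\|_{L^2}}\omega,\qquad
\lim_{t\downarrow0}E(u(t))=m_*\Ve(x_0)+\frac{m_*|\xi|^2+\omega^2\|yQ\|_{L^2}^2}4 .
\end{equation}
Moreover
\begin{equation}\label{prof}
\Big\||u(t)|-\ell(t)^{-N/2}Q\Big(\frac{d(\cdot,X(t))}{\ell(t)}\Big)\Big\|_{L^2}=O(t^2),
\end{equation}
where $\ell(t)=\omega t+O(t^2)$ and $X$ is a smooth curve with
\begin{equation}\label{newton}
X(0)=x_0,\qquad\dot X(0)=\xi,\qquad\nabla_t\dot X(0)=2B(x_0)\xi-2\nabla\Ve(x_0).
\end{equation}
\end{theorem}

The next result shows that the mass, the rate and the range of energies in Theorem \ref{t1} are optimal.

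\begin{theorem}\label{t2}
Let $M$ be closed, and let $u$ be a solution which blows up and satisfies $E_u:=\limsup_{t\downarrow0}E(u(t))<\infty$. Then its mass is at least $m_*$. If its mass equals $m_*$, there are $x_0\in M$ and $c,C>0$ such that, for small $t$,
\[
\int_Md(x,x_0)^2|u(t)|^2\le Ct^2,\qquad\|\nabla u(t)\|_{L^2}\ge\frac ct,\qquad E_u\ge m_*\Ve(x_0).
\]
\end{theorem}

\begin{remark}
On a closed manifold, the set of points at which minimal mass blow-up with energy $E$ occurs thus contains $\{m_*\Ve<E\}$ and is contained in $\{m_*\Ve\le E\}$. For $A=0$ and $V=0$ on the unit sphere $\mathbb S^2$, every energy above $-2\kappa m_*$ occurs at every point, and no energy below this value occurs. Theorem \ref{t1} also applies to hyperbolic spaces.
\end{remark}

\begin{remark}
We do not prove uniqueness, and we do not decide the borderline case $E=m_*\Ve(x_0)$. For $N\ge3$ our solutions are weak solutions in the above sense, whose energy never exceeds the limit in \eqref{rate}.
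\end{remark}

The starting point is an idea of Wang and Zhao \cite{WZ}. They study standing waves in a magnetic field with constant electric potential, where the leading term of the energy does not depend on the position of a peak. They add to the ground state an explicit corrector which absorbs the first Taylor term of $A$. The curvature $B$ of the connection then appears at the next order and locates the peaks. Their corrector is the first term of the phase that leads to the radial gauge. We use this phase for $A$, together with its counterpart for the metric, namely almost normal coordinates with $\det g=1$. In these variables the leading error exerts no force on the position or the scale of the bubble (Lemma \ref{cancel}). The correction can then be continued to all orders, and the curvature of $g$ appears in the energy.

For stationary problems, the scalar curvature term is known from \cite{BP,MP}. To pass from approximate to exact solutions we integrate from the singular time and use compactness, as in \cite{Me90,RS}. As in \cite{KMR}, an approximation of very high order compensates for large constants in the estimates. The proof of Theorem \ref{t2} uses Banica's observation \cite{Ba} that the energy controls the current at the critical mass.

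Section \ref{s2} contains the ansatz and the estimate of its error. The linear estimate and the nonlinear problem are treated in Section \ref{s3}. The energy is expanded in Section \ref{s4}, and the theorems are proved in Section \ref{s5}.

\medskip
\noindent\textbf{Notations.}\\
1. $\|\cdot\|$ is the $L^2$ norm, $\la u,v\ra=\operatorname{Re}\int u\bar v$, and $\|w\|_\ell^2=\|w\|^2+\ell^2\|\nabla w\|^2$.\\
2. $f(z)=|z|^{p-1}z$, $f'$ is its real differential, and $\beta=\min\{p-1,1\}$.\\
3. $\cE(v)=\int|\nabla v|^2-\frac2{p+1}|v|^{p+1}$, on $M$ or on $\R^N$.\\
4. $\la y\ra=(1+|y|^2)^{1/2}$, $\Lambda=\frac N2+y\cdot\nabla$, and repeated indices are summed.\\
5. $O(t^\infty)$ means $O(t^k)$ for every $k$.

\section{Ansatz}\label{s2}

We first recall classical facts about $Q$, see \cite{Kw,W83,W85} and also \cite{LMR,Mat,RS}. The function $Q$ is comparable to $\la y\ra^{-(N-1)/2}\E^{-|y|}$, and $|\partial^\alpha Q|\le C_\alpha Q$. On $\R^N$,
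\begin{equation}\label{GN}
\cE(v)\ge\big(1-(\|v\|^2/m_*)^{2/N}\big)\|\nabla v\|^2 ,
\end{equation}
and the non-negative functions with $\|v\|^2=m_*$ and $\cE(v)=0$ are the functions $\lambda^{-N/2}Q((\cdot-z)/\lambda)$. The real-linear operator $\cL\varphi=-\Delta\varphi+\varphi-f'(Q)\varphi$ has kernel $\operatorname{span}_\R\{\I Q,\partial_1Q,\dots,\partial_NQ\}$, and
\begin{gather}
\cL\Lambda Q=-2Q,\qquad\cL(\I y_jQ)=-2\I\partial_jQ,\qquad\cL(\I|y|^2Q)=-4\I\Lambda Q,\label{alg}\\
\la Q,\Lambda Q\ra=0,\qquad\la y_jQ,\partial_kQ\ra=-\tfrac12m_*\delta_{jk},\qquad\la|y|^2Q,\Lambda Q\ra=-\|yQ\|^2.\label{prod}
\end{gather}
With $\mathcal B=\{Q,\ \I Q,\ y_1Q,\dots,y_NQ,\ |y|^2Q\}$, one has
\begin{equation}\label{coer0}
\la\cL v,v\ra\ge c\|v\|_{H^1}^2-C\sum_{\varphi\in\mathcal B}\la v,\varphi\ra^2,\qquad v\in H^1(\R^N,\mathbb C).
\end{equation}

Let $\cY$ be the space of smooth functions each of whose derivatives is bounded by $Q$ times a polynomial. If $F\in\cY$ is orthogonal to $\ker\cL$, then $\cL\varphi=F$ has a solution in $\cY$. Indeed, the Fredholm alternative and elliptic regularity give a bounded solution. Iterating $\varphi=(1-\Delta)^{-1}(F+f'(Q)\varphi)$ improves its exponential decay rate by $p-1$ at each step, until the rate $1$ is reached up to a polynomial factor. The derivatives are treated in the same way.

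Now we normalize the coefficients near $x_0$. Take normal coordinates at $x_0$ and replace $x_1$ by $\int_0^{x_1}\sqrt{\det g}\,dx_1$. This changes the coordinates by $O(|x|^3)$. In the new chart, which we call \emph{adapted},
\[
\det g=1,\qquad g^{-1}=\mathrm{Id}+h,\qquad h=h_2+h_3+O(|x|^4),
\]
where $h_k$ is homogeneous of degree $k$. Since $\det g=1$, we have $\operatorname{tr}h=O(|x|^4)$, so $h_2$ and $h_3$ are trace-free. The formula for the linearized scalar curvature then gives
\begin{equation}\label{scal}
\Sc=-\partial_j\partial_kh^{jk}+O(|x|^2).
\end{equation}
Next we perform a gauge transformation with a compactly supported phase which equals $\int_0^1A(\tau x)\cdot x\,d\tau$ near $0$. After it, $A(x)\cdot x=0$ near $0$, and so
\[
A(x)=-\tfrac12B_0x+O(|x|^2),\qquad B_0=B(x_0).
\]
Multiplying $u$ by $\E^{\I V(x_0)t}$, we also assume $V(x_0)=0$ during the construction.

Given smooth functions $X(t)\in\R^N$ and $\ell(t)>0$, set
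\[
y=\frac{x-X}\ell,\qquad\Theta=\gamma(t)+\frac{\ell\dot\ell}4|y|^2+\frac\ell2\dot X\cdot y,\qquad\dot\gamma=\frac1{\ell^2}+\frac{|\dot X|^2}4 .
\]
A direct computation gives, for any $\varphi(t,y)$,
\begin{equation}\label{conj}
(\I\partial_t-H)\big(\ell^{-N/2}\E^{\I\Theta}\varphi\big)=\ell^{-N/2-2}\E^{\I\Theta}\big(\I\ell^2\partial_t\varphi+\Delta\varphi-\varphi+\cK\varphi\big).
\end{equation}
Here $\cK$ is the symmetric complex-linear operator
\[
\cK=-\frac{\ell^3\ddot\ell}4|y|^2-\frac{\ell^3}2\ddot X\cdot y-\ell^2V+(\nabla+\I b-\I a)\cdot g^{-1}(\nabla+\I b-\I a)-(\nabla+\I b)\cdot(\nabla+\I b),
\]
where $a=\ell A$, $b=\frac\ell2(\dot\ell y+\dot X)$, and $g,A,V$ are evaluated at $X+\ell y$. Expanding these coefficients at $0$, we write
\begin{gather*}
\cK=-\frac{\ell^3\ddot\ell}4|y|^2-\frac{\ell^3}2\ddot X\cdot y+\cK_0+\cK_1,\\
\cK_0\varphi=\Div\big(h_2(X+\ell y)\nabla\varphi\big)+\I\ell\,B_0(X+\ell y)\cdot\nabla\varphi .
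\end{gather*}
The operator $\cK_0$ is homogeneous of degree two in $(X,\ell)$. Every Taylor term of $\cK_1$ has degree at least three in $(X,\ell)$, and is polynomial in $\dot X$, $\dot\ell$ and $y$. The whole construction rests on the following cancellation.

\begin{lemma}\label{cancel}
Let $q=(q^{jk})$ be a symmetric trace-free matrix of quadratic forms. For all $X\in\R^N$ and $\ell\in\R$,
\begin{equation}\label{mom}
\int_{\R^N}q^{jk}(X+\ell y)\,\partial_jQ\,\partial_kQ\,dy=\kappa m_*\ell^2\,\partial_j\partial_kq^{jk}.
\end{equation}
Moreover $\cK_0Q$ is orthogonal to $\I Q$, $\partial_jQ$ and $\Lambda Q$ for all $X$ and $\ell$.
\end{lemma}

\begin{proof}
Expand $q(X+\ell y)$ in $y$. The constant term contributes a multiple of $\operatorname{tr}q(X)=0$, and the linear term is odd. For the quadratic term we use that the mean of $\theta_a\theta_b\theta_j\theta_k$ over the unit sphere is $(\delta_{ab}\delta_{jk}+\delta_{aj}\delta_{bk}+\delta_{ak}\delta_{bj})/(N(N+2))$, and again $\operatorname{tr}q=0$. This gives \eqref{mom}.

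By \eqref{mom} and a change of variables, the integral in \eqref{mom} does not change when $Q$ is replaced by $\lambda^{-N/2}Q((\cdot-z)/\lambda)$. Take $q=h_2$ and differentiate at $(\lambda,z)=(1,0)$. It follows that $\operatorname{Re}\cK_0Q$ is orthogonal to $\Lambda Q$ and $\partial_jQ$. Finally, $B_0y\cdot\nabla Q=0$ because $B_0$ is antisymmetric. Hence $\operatorname{Im}\cK_0Q=\ell B_0X\cdot\nabla Q$, which is odd.
\end{proof}

By \eqref{conj}, the function $\ell^{-N/2}\E^{\I\Theta}P$ solves \eqref{nls} when
\[
S:=\I\ell^2\partial_tP+\Delta P-P+f(P)+\cK P
\]
vanishes. We first solve $S=0$ in formal power series in $t$. The nonlinear term is expanded as $f(P)=Q^pf(P/Q)$, using that $f$ is smooth near $1$. In this way all coefficients lie in $\cY$.

\begin{proposition}\label{formal}
There are formal series
\[
X=\xi t+\big(B_0\xi-\nabla\Ve(x_0)\big)t^2+\cdots,\qquad\ell=\omega t+\cdots,\qquad P=Q+\sum_{k\ge2}t^kP_k,
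\]
with $P_k\in\cY$ and $\la P_2,Q\ra=0$, such that $S=0$.
\end{proposition}

\begin{proof}
We construct, by induction on $k\ge2$, polynomials $X,\ell,P$ in $t$ such that
\begin{equation}\label{Hk}
S=t^kF+O(t^{k+1}),\qquad\|P\|^2=m_*+\mu t^k+O(t^{k+1})
\end{equation}
for some $F\in\cY$ and $\mu\in\R$.

For $k=2$ take $X=\xi t$, $\ell=\omega t$ and $P=Q$. Then $\mu=0$, and $F$ is the value of $\cK_0Q$ at $(X,\ell)=(\xi,\omega)$. By Lemma \ref{cancel} we can solve $\cL P_2=F$, and $2\la P_2,Q\ra=-\la F,\Lambda Q\ra=0$ by \eqref{alg}. Thus \eqref{Hk} holds for $k=3$ with $P=Q+t^2P_2$.

Assume \eqref{Hk} for some $k\ge3$. Since $\cK$ is symmetric,
\[
\la S,\I P\ra=\tfrac12\ell^2\partial_t\|P\|^2=O(t^{k+1}),
\]
and therefore $\la F,\I Q\ra=0$. Replace $(X,\ell,P)$ by $(X+\eta t^{k-1},\ \ell+\sigma t^{k-1},\ P+t^k\varphi)$, with $\eta\in\R^N$, $\sigma\in\R$ and $\varphi\in\cY$. Then $\cK_1$ changes by $O(t^{k+1})$. So does $\I\ell^2\partial_tP$, because $\partial_tP=O(t)$. The function $\cK_0Q$ changes by $t^kW+O(t^{k+1})$, where $W$ is orthogonal to $\I Q$, $\partial_jQ$ and $\Lambda Q$ by Lemma \ref{cancel}. Hence the new coefficient of $t^k$ in $S$ is $\widetilde F-\cL\varphi$, where
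\[
\widetilde F=F+W-(k-1)(k-2)\,\omega^3\Big(\frac\sigma4|y|^2+\frac12\eta\cdot y\Big)Q .
\]
We have $\la\widetilde F,\I Q\ra=0$. By \eqref{prod} we can choose $\eta$ so that $\la\widetilde F,\partial_jQ\ra=0$ for all $j$, and $\sigma$ so that $\la\widetilde F,\Lambda Q\ra=\mu$. Let $\varphi\in\cY$ solve $\cL\varphi=\widetilde F$. Then $2\la\varphi,Q\ra=-\mu$ by \eqref{alg}. So \eqref{Hk} holds with $k+1$ in place of $k$.

It remains to compute $\eta$ at the step $k=3$. By \eqref{alg}, $\operatorname{Im}P_2$ equals $-\frac\omega2(B_0\xi\cdot y)Q$ up to a multiple of $Q$. For $X=\xi t$ and $\ell=\omega t$ we have $a\cdot b=0$, because $A(x)\cdot x=0$. Thus
\[
\operatorname{Re}F=-2\omega^2\operatorname{Im}P_2+\Div\big(h_3(\xi+\omega y)\nabla Q\big)-\omega^2\,\nabla V(x_0)\cdot(\xi+\omega y)\,Q .
\]
Integration by parts, \eqref{mom} with $q=\partial_mh_3$, and \eqref{scal} give
\[
\big\la\Div(h_3(\xi+\omega y)\nabla Q),\partial_mQ\big\ra=\frac\omega2\int(\partial_mh_3^{jk})(\xi+\omega y)\,\partial_jQ\,\partial_kQ=-\frac{\omega^3}2\kappa m_*\,\partial_m\Sc(x_0).
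\]
So the conditions $\la\widetilde F,\partial_mQ\ra=0$ read $\eta=B_0\xi-\nabla V(x_0)+\kappa\nabla\Sc(x_0)$.
\end{proof}

We now sum these series. Choose smooth functions $X(t)$ and $\ell(t)$ with the Taylor series above. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\Omega_t=\{|y|\le2\log^2\ell(t)\}$. Choose $\tau_k\downarrow0$ so that $\sum_{|\alpha|\le3}|\partial^\alpha P_k|\le4^{-k}t^{-1}Q$ on $\Omega_t$ whenever $0<t\le2\tau_k$. Set $P=Q+\sum_{k\ge2}\chi(t/\tau_k)t^kP_k$. For every $k\ge2$ and small $t$,
\begin{equation}\label{borel}
\Big|(t\partial_t)^j\partial^\alpha\Big(P-Q-\sum_{i=2}^kt^iP_i\Big)\Big|\le C_kt^kQ\quad\text{on }\Omega_t,\qquad j\le2,\ |\alpha|\le3 .
\end{equation}
Our approximate solution, defined for $t$ in a small interval $(0,t_1]$, is
\begin{equation}\label{U}
U=\cT P,\qquad\text{where}\quad\cT\varphi=\chi\Big(\frac{|y|}{\log^2\ell}\Big)\ell^{-N/2}\E^{\I\Theta}\varphi ,
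\end{equation}
extended by zero to $M$. We also put
\[
R=\I\partial_tU-HU+f(U),\qquad L_U=H-f'(U),\qquad Y=\partial_tU-\I\ell^{-2}U .
\]

\begin{proposition}\label{error}
The following estimates hold as $t\downarrow0$.
\begin{enumerate}
\item[(a)] $\|R\|+\|\partial_tR\|=O(t^\infty)$.
\item[(b)] $\|U-\cT Q\|_\ell=O(t^2)$, and $\|\ell^2(L_U-\I\partial_t)\cT\varphi-\cT\cL\varphi\|=O(t^2)$ for each fixed $\varphi\in\cY$.
\item[(c)] $Y=Y_1+Y_2$, where $|Y_1|\le Ct^{-1}\la y\ra^2|U|$ and $\|Y_2\|_{H^1}=O(t^\infty)$. In particular $\|Y\|\le C/t$.
\item[(d)] $\|U\|^2=m_*+O(t^\infty)$ and $\frac d{dt}E(U)=O(t^\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|y|\ge\log^2\ell$ we have $Q\le C\E^{-\log^2\ell}=O(t^\infty)$. So all terms produced by the cut-off are $O(t^\infty)$. On $\Omega_t$, polynomials in $y$ are bounded by powers of $|\log t|$. By \eqref{borel}, $P/Q$ is therefore uniformly close to $1$ there.

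Taylor's formula, \eqref{borel} and Proposition \ref{formal} now show that $|S|+|\nabla S|+|\partial_tS|\le O(t^\infty)Q$ on $\Omega_t$. With \eqref{conj} this gives (a).

For (b), use \eqref{conj} and \eqref{borel} with $k=2$. On $\Omega_t$, the functions $P-Q$, $\nabla(P-Q)$, $\cK\varphi$ and $(f'(P)-f'(Q))\varphi$ are bounded by $t^2Q$ times a fixed polynomial.

For (c), let $Y_2$ be the term in which $\partial_t$ falls on the cut-off. At fixed $x$ we have $\partial_t\Theta=\ell^{-2}+O(\la y\ra^2)$ and $\partial_ty=O(\la y\ra/t)$. Also $|\nabla P|+|\partial_tP|\le C|P|$ on $\Omega_t$. These facts give the bound on $Y_1$.

Finally $\frac d{dt}\|U\|^2=2\la R,\I U\ra$ and $\frac d{dt}E(U)=-2\la R,\partial_tU\ra$, while $\|U\|^2\to m_*$. This proves (d).
\end{proof}

\section{The linear estimate and the nonlinear problem}\label{s3}

In this section we show that solutions which start on $U$ close to the singular time remain close to $U$. We begin with the quadratic form
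\[
\cQ(w)=\ell^2\la L_Uw,w\ra+\|w\|^2 .
\]

\begin{lemma}\label{coer}
There are $c,C>0$ such that, for small $t$ and all $w\in H^1(M,\mathbb C)$,
\[
\cQ(w)\ge c\|w\|_\ell^2-C\sum_{\varphi\in\mathcal B}\la w,\cT\varphi\ra^2 .
\]
\end{lemma}

\begin{proof}
Take real functions with $\chi_1^2+\chi_2^2=1$ and $\ell|\nabla\chi_j|=o(1)$, such that $\chi_1=1$ for $|y|\le\frac12\log^2\ell$ and $\chi_1$ is supported in $\{|y|\le\log^2\ell\}$. Then
\[
\cQ(w)=\cQ(\chi_1w)+\cQ(\chi_2w)+o(1)\|w\|^2 .
\]
On the support of $\chi_2$ we have $\ell^2|U|^{p-1}=o(1)$, so $\cQ(\chi_2w)\ge\frac12\|\chi_2w\|_\ell^2$.

Write $\chi_1w=\ell^{-N/2}\E^{\I\Theta}v(y)$. On the support of $v$, the functions $h$, $a$, $b$, $\ell^2V$ and $f'(P)-f'(Q)$ tend to zero uniformly. Hence $\|v\|_{H^1}=(1+o(1))\|\chi_1w\|_\ell$ and
\[
\cQ(\chi_1w)=\la\cL v,v\ra+o(1)\|v\|_{H^1}^2 .
\]
Also $\la v,\varphi\ra=\la w,\cT\varphi\ra+o(1)\|w\|$ for $\varphi\in\mathcal B$. The lemma follows from \eqref{coer0}.
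\end{proof}

The Gagliardo--Nirenberg inequality on $M$ gives
\begin{equation}\label{sob}
\ell^2\int_M|w|^{p+1}\le C\|w\|_\ell^{p+1}.
\end{equation}
We also have $|f'(z_1)-f'(z_2)|\le C(|z_1|+|z_2|)^{p-1-\beta}|z_1-z_2|^\beta$. By H\"older's inequality it follows that, for $\|w\|_\ell\le1$,
\begin{multline}\label{taylor}
\ell^2E(U+w)+\|U+w\|^2\\
=\ell^2E(U)+\|U\|^2+2\big\la\ell^2(HU-f(U))+U,w\big\ra+\cQ(w)+O(\|w\|_\ell^{2+\beta}).
\end{multline}

To avoid any Cauchy theory for \eqref{nls}, we truncate the nonlinearity. For large $n$ let
\[
\Gamma_n=n+2\sup_{1/n\le t\le t_1}\|U(t)\|_{L^\infty},\qquad f_n(z)=\min\{|z|,\Gamma_n\}^{p-1}z ,
\]
and consider
\begin{equation}\label{trunc}
\I\partial_tu_n=Hu_n-f_n(u_n),\qquad u_n(1/n)=U(1/n).
\end{equation}
The operator $H$ is self-adjoint and bounded below with form domain $H^1$, and $f_n$ is globally Lipschitz. By \cite[Theorem 3.3.1]{Ca}, \eqref{trunc} has a solution $u_n\in C(\R;H^1)\cap C^1(\R;H^{-1})$ which conserves the mass and the truncated energy. The truncated energy is at least $E$, and it equals $E$ at $U(1/n)$. Therefore
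\begin{equation}\label{cons}
\|u_n(t)\|=\|U(1/n)\|,\qquad E(u_n(t))\le E(U(1/n)).
\end{equation}

\begin{proposition}\label{apriori}
For every sufficiently large $K$ there is $t_K\in(0,t_1]$, independent of $n$, such that
\[
\|u_n(t)-U(t)\|_{H^1}\le t^{K-3}\qquad\text{for }1/n\le t\le t_K .
\]
\end{proposition}

\begin{proof}
Assume $K\beta\ge3$. Throughout this proof, $C$ and the constants in $O(\cdot)$ do not depend on $K$, $n$ or $t$. We take $t_K$ so small that each of the finitely many terms of size $O(t^\infty)$ below is at most $t^{3K}$.

Let $\theta(t)=\arg\int u_n\bar U$, with $\theta(1/n)=0$, and write $\E^{-\I\theta}u_n=U+w$. Then $w(1/n)=0$ and $\la\I w,U\ra=0$. Let $[1/n,t^*]$ be the largest subinterval of $[1/n,t_K]$ on which $\theta$ is defined and
\begin{equation}\label{boot}
\|w(t)\|_\ell\le t^K .
\end{equation}
On this interval $|\int u_n\bar U|\ge m_*/2$, so $\theta$ is of class $C^1$. We shall improve \eqref{boot} by a factor $\frac12$.

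\emph{Step 1: the equation.} We have
\[
\I\partial_tw=L_Uw+G,\qquad G=\dot\theta(U+w)-\cN-R,\qquad\cN=f_n(U+w)-f(U)-f'(U)w .
\]
So for any smooth $Z(t,x)$ supported in the chart,
\begin{equation}\label{test}
\frac d{dt}\la\I w,Z\ra=\la w,(L_U-\I\partial_t)Z\ra+\la G,Z\ra .
\end{equation}
Where $|w|\le|U|/2$, the truncation is inactive and $|\cN|\le C|U|^{p-2}|w|^2$. Elsewhere $|\cN|\le C|w|^p$. In both cases
\begin{equation}\label{Npt}
|\cN|\le C(|U|+|w|)^{p-1-\beta}|w|^{1+\beta},\qquad|U||\cN|\le C\big(|U|^{p-1}|w|^2+|w|^{p+1}\big).
\end{equation}
The first bound, \eqref{sob} and \eqref{boot} give
\begin{equation}\label{NZ}
|\la\cN,Z\ra|\le C\ell^{-2}\|w\|_\ell^{1+\beta}\|Z\|_\ell\le Ct^{K+1}\|Z\|_\ell .
\end{equation}

\emph{Step 2: mass and phase.} By \eqref{cons} and Proposition \ref{error}(d), $2\la w,U\ra+\|w\|^2=O(t^{3K})$. Hence
\begin{equation}\label{mass}
|\la w,U\ra|\le Ct^{2K}.
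\end{equation}
Take $Z=U$ in \eqref{test}. The left side vanishes, and $(L_U-\I\partial_t)U=-(p-1)f(U)-R$ has norm $O(t^{-2})$. With \eqref{NZ} we get
\begin{equation}\label{phase}
|\dot\theta|\le Ct^{K-2}.
\end{equation}

\emph{Step 3: the directions in $\mathcal B$.} For $\varphi\in\cY$ put $z_\varphi=\la\I w,\cT\varphi\ra$, so that $z_{\I\varphi}=\la w,\cT\varphi\ra$. From $\la\I w,U\ra=0$, \eqref{mass} and Proposition \ref{error}(b),
\begin{equation}\label{z0}
|z_Q|+|z_{\I Q}|\le Ct^{K+2}.
\end{equation}
If $\la Q,\varphi\ra=0$, then $\la U+w,\cT\varphi\ra=O(t^2)$. In this case \eqref{test}, \eqref{NZ}, \eqref{phase} and Proposition \ref{error}(b) give
\[
\dot z_\varphi=\ell^{-2}z_{\I\cL\varphi}+O(t^K).
\]
We apply this to $\partial_jQ$, $\Lambda Q$, $\I y_jQ$ and $\I|y|^2Q$. By \eqref{alg} and \eqref{z0},
\begin{align*}
\dot z_{\partial_jQ}&=O(t^K),&\dot z_{\I y_jQ}&=2\ell^{-2}z_{\partial_jQ}+O(t^K),\\
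\dot z_{\Lambda Q}&=O(t^K),&\dot z_{\I|y|^2Q}&=4\ell^{-2}z_{\Lambda Q}+O(t^K).
\end{align*}
All these quantities vanish at $t=1/n$. Integrating the left column gives $|z_{\partial_jQ}|+|z_{\Lambda Q}|\le Ct^{K+1}/K$. Integrating the right column and recalling \eqref{z0}, we obtain
\begin{equation}\label{z1}
\sum_{\varphi\in\mathcal B}|\la w,\cT\varphi\ra|\le C\Big(\frac1K+t\Big)t^K .
\end{equation}

\emph{Step 4: the linear part of the energy.} Differentiating the definition of $R$ gives $(\I\partial_t-L_U)\partial_tU=\partial_tR$. Since $f'(U)(\I U)=\I f(U)$, we also have $(\I\partial_t-L_U)(\I U)=\I R$. Therefore
\[
(\I\partial_t-L_U)Y=\partial_tR-\I\ell^{-2}R-2\dot\ell\ell^{-3}U .
\]
By \eqref{mass}, $|\la w,(L_U-\I\partial_t)Y\ra|\le Ct^{2K-3}$.

We next bound $\la G,Y\ra$. We have $\la R,Y\ra=O(t^\infty)$ and $\la U,Y\ra=\la R,\I U\ra=O(t^\infty)$. So \eqref{phase} and $\|Y\|\le C/t$ give $|\dot\theta\la U+w,Y\ra|\le Ct^{2K-3}$. By \eqref{NZ}, $\la\cN,Y_2\ra=O(t^\infty)$. For $Y_1$ we use the second bound in \eqref{Npt}. On the support of $U$ we have $\la y\ra^2|U|^{p-1}\le Ct^{-2}$ and $\la y\ra^2\le C\log^4t$. With \eqref{sob} this gives
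\[
|\la\cN,Y_1\ra|\le Ct^{-3}\big(\|w\|^2+\log^4t\,\|w\|_\ell^{p+1}\big)\le Ct^{2K-3}.
\]
Now take $Z=Y$ in \eqref{test} and integrate from $1/n$. We find
\begin{equation}\label{lin}
|\la\I w,Y\ra|\le\frac CKt^{2K-2}.
\end{equation}

\emph{Step 5: conclusion.} By \eqref{cons} and Proposition \ref{error}(d), the left side of \eqref{taylor} is at most $\ell^2E(U)+\|U\|^2+Ct^{3K}$. Moreover $\ell^2(HU-f(U))+U=\ell^2(\I Y-R)$. So \eqref{taylor} and \eqref{lin} give $\cQ(w)\le C(K^{-1}+t)t^{2K}$. Lemma \ref{coer} and \eqref{z1} then yield
\[
\|w\|_\ell^2\le C\Big(\frac1K+t\Big)t^{2K}\le\frac14t^{2K},
\]
provided $K$ is large and $t_K$ is small. Hence $t^*=t_K$.

Finally $|\theta|\le Ct^{K-1}$ by \eqref{phase}, and $\|U\|_{H^1}\le C/t$. Thus $\|u_n-U\|_{H^1}\le Ct^{K-2}$, which is at most $t^{K-3}$ for small $t$.
\end{proof}

\section{The reduced energy}\label{s4}

We first compute the energy of the ansatz. Then we show that its curvature term is a lower bound for all concentrating functions of mass $m_*$.

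\begin{proposition}\label{energy}
With the normalization $V(x_0)=0$,
\[
\lim_{t\downarrow0}E(U(t))=-\kappa m_*\Sc(x_0)+\frac{m_*|\xi|^2+\omega^2\|yQ\|^2}4 .
\]
\end{proposition}

\begin{proof}
Up to $O(t^\infty)$, the quantity $\ell^2E(U)$ equals
\[
\int_{\Omega_t}\big|(\nabla+\I b-\I a)P\big|_g^2+\ell^2V|P|^2-\frac2{p+1}|P|^{p+1}\,dy .
\]
Insert $P=Q+t^2P_2+O(t^3)$. Here $b=O(t)$, while $a$, $h$ and $\operatorname{Im}(\bar P\nabla P)$ are $O(t^2)$, and $\ell^2V=O(t^3)$. These bounds hold with polynomial weights, which the decay of $Q$ absorbs. Since $\cE(Q)=0$ and $\cE'(Q)=-2Q$,
\[
\ell^2E(U)=-2t^2\la Q,P_2\ra+\int h_2^{jk}(X+\ell y)\,\partial_jQ\,\partial_kQ+\int|b|^2Q^2+O(t^3).
\]
The first term vanishes. The second equals $-\kappa m_*\ell^2\Sc(x_0)$ by \eqref{mom} and \eqref{scal}. The third equals $\frac{\ell^2}4\big(m_*|\dot X|^2+\dot\ell^2\|yQ\|^2\big)$.
\end{proof}

In the rest of this section $M$ is closed. For every $\delta>0$ there is $C_\delta$ such that
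\begin{equation}\label{GNM}
\frac2{p+1}\int_M|v|^{p+1}\le(1+\delta)\Big(\frac{\|v\|^2}{m_*}\Big)^{2/N}\big(\|\nabla v\|^2+C_\delta\|v\|^2\big).
\end{equation}
To see this, take a partition $\sum\chi_j^2=1$ subordinate to charts in which $g$ is nearly Euclidean. Then $\|v\|_{L^{p+1}}^2\le\sum\|\chi_jv\|_{L^{p+1}}^2$. Apply \eqref{GN} to each $\chi_jv$, and use H\"older's inequality for the sum.

\begin{proposition}\label{lower}
Let $v_n\in H^1(M)$ be non-negative, with $\|v_n\|^2=m_*$, $\|\nabla v_n\|\to\infty$ and $\cE(v_n)\le C$. Then there is $x_0\in M$ such that, along a subsequence,
\[
v_n^2\rightharpoonup m_*\delta_{x_0},\qquad\liminf_{n\to\infty}\cE(v_n)\ge-\kappa m_*\Sc(x_0).
\]
\end{proposition}

\begin{proof}
Put $\lambda_n=\|\nabla Q\|/\|\nabla v_n\|$. The energy bound gives $\lambda_n^2\int v_n^{p+1}\ge c>0$. Cover $M$ by balls of radius $\lambda_n$ with bounded overlap, and apply the Gagliardo--Nirenberg inequality in each of them. It follows that some ball $B(x_n,\lambda_n)$ carries a mass bounded away from zero. We may assume $x_n\to x_0$. We work in adapted charts centred at $x_n$, whose constants are uniform in $n$. Along a subsequence, $\lambda_n^{N/2}v_n(\lambda_n\,\cdot)$ converges weakly in $H^1_{\rm loc}$ to some $\phi\in H^1(\R^N)$ with $\phi\ge0$ and $0<\|\phi\|^2\le m_*$.

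Let $r_n=v_n-\chi\big(|x|/(\lambda_n\log^2\lambda_n)\big)\lambda_n^{-N/2}\phi(x/\lambda_n)$. Weak convergence and the Brezis--Lieb lemma give
\begin{gather*}
\|r_n\|^2=m_*-\|\phi\|^2+o(1),\qquad\lambda_n^2\|\nabla r_n\|^2=\|\nabla Q\|^2-\|\nabla\phi\|^2+o(1),\\
\cE(\phi)+\lambda_n^2\cE(r_n)=\lambda_n^2\cE(v_n)+o(1)\le o(1).
\end{gather*}
By \eqref{GN}, $\cE(\phi)\ge0$. By \eqref{GNM}, $\lambda_n^2\cE(r_n)\ge c\lambda_n^2\|\nabla r_n\|^2-o(1)$. Hence $\lambda_n\|\nabla r_n\|\to0$ and $\cE(\phi)=0$. This forces $\|\phi\|^2=m_*$ and $\|\nabla\phi\|=\|\nabla Q\|$. So $\phi$ is a translate of $Q$ and $\|r_n\|_{\lambda_n}\to0$. In particular $v_n^2\rightharpoonup m_*\delta_{x_0}$.

By \eqref{prod} and the implicit function theorem, there are $\ell=\ell_n=(1+o(1))\lambda_n$ and $X=X_n=O(\lambda_n)$ with the following property. The function $\ell^{N/2}v_n(X+\ell y)-Q$, with $v_n$ extended by zero outside the chart, tends to zero in $L^2(\R^N)$ and is orthogonal to $y_jQ$ and $|y|^2Q$. Define $\cT$ by \eqref{U} with $\Theta=0$, and put $U_n=\cT Q$ and $w_n=v_n-U_n$. Then $w_n$ is real and $\|w_n\|_\ell\to0$. The mass constraint gives $\la w_n,U_n\ra=-\frac12\|w_n\|^2+O(\ell^\infty)$. Thus
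\[
\sum_{\varphi\in\mathcal B}|\la w_n,\cT\varphi\ra|\le\|w_n\|^2+O(\ell^\infty).
\]
From \eqref{mom}, \eqref{scal} and the equation of $Q$,
\begin{gather*}
\ell^2\cE(U_n)+\|U_n\|^2=m_*-\kappa m_*\ell^2\Sc(x_n)+O(\ell^3),\\
\big\|\ell^2(-\Delta_gU_n-f(U_n))+U_n\big\|\le C\ell^2 .
\end{gather*}
Lemma \ref{coer} and \eqref{taylor} hold for $U_n$, with $A=0$ and $V=0$, by the same proofs. They give
\[
\ell^2\cE(v_n)\ge-\kappa m_*\ell^2\Sc(x_n)-C\ell^3-C\ell^2\|w_n\|_\ell+\frac c2\|w_n\|_\ell^2\ge-\kappa m_*\ell^2\Sc(x_n)-C'\ell^3 .
\]
Dividing by $\ell^2$ finishes the proof.
\end{proof}

\section{Proof of the main theorems}\label{s5}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix one admissible $K$ in Proposition \ref{apriori} and let $t_0=t_K$. On compact subintervals of $(0,t_0]$, the sequence $u_n$ is bounded in $H^1$. Since $|f_n(z)|\le|z|^p$, the sequence $\partial_tu_n$ is bounded in $H^{-1}$ there. By the Arzel\`a--Ascoli theorem, along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\in(0,t_0]$. The convergence is strong in $L^{p+1}_{\rm loc}$, and $\Gamma_n\to\infty$. So $f_n(u_n(t))\to f(u(t))$ in $L^1_{\rm loc}$, and $u$ is a solution of \eqref{nls}.

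The functions $u_n$ do not depend on $K$. Hence Proposition \ref{apriori}, applied with every large $K$, gives
\begin{equation}\label{final}
\|u(t)-U(t)\|_{H^1}=O(t^\infty).
\end{equation}
The mass of $u$ is constant, so it equals $\lim\|U(t)\|^2=m_*$. Since $\ell\|\nabla U\|\to\|\nabla Q\|$, we obtain the first limit in \eqref{rate}. The second follows from \eqref{final} and Proposition \ref{energy}, once the constant $V(x_0)$ is restored. Also $\|u_n(t)\|\to\|u(t)\|$, so $u_n(t)\to u(t)$ in $L^2\cap L^{p+1}$. By \eqref{cons}, $E(u(t))$ therefore never exceeds the limit in \eqref{rate}.

On $\Omega_t$ we have $d(x,X)=\ell|y|\big(1+O(t^2\la y\ra^2)\big)$. Outside $\{|y|\le\log^2\ell\}$, both functions in \eqref{prof} are $O(t^\infty)$ in $L^2$, because the volume of balls grows at most exponentially. So \eqref{prof} follows from \eqref{final} and Proposition \ref{error}(b). The Christoffel symbols of the adapted chart vanish at $x_0$, so \eqref{newton} follows from Proposition \ref{formal}. Undoing the gauge transformation does not affect these conclusions.
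\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put $\rho=|u|^2$ and $j=\operatorname{Im}\big(\bar u(\nabla-\I A)u\big)$. With the convention $|j|^2/\rho=0$ where $\rho=0$, we have $|(\I\nabla+A)u|^2=\big|\nabla|u|\big|^2+|j|^2/\rho$ almost everywhere. Hence
\begin{equation}\label{split}
E(u)=\cE(|u|)+\int_M\frac{|j|^2}\rho+\int_MV\rho .
\end{equation}
If the mass were below $m_*$, then \eqref{GNM} and \eqref{split} would bound $u$ in $H^1$ near $t=0$, which is excluded.

Suppose that the mass is $m_*$. By Proposition \ref{lower}, $\cE$ is bounded below on non-negative functions of mass $m_*$. So \eqref{split} gives $\int|j|^2/\rho\le C$ for small $t$. Choose $s_n\downarrow0$ with $\|\nabla u(s_n)\|\to\infty$. Then $v_n=|u(s_n)|$ satisfies the assumptions of Proposition \ref{lower}, which provides a point $x_0$. Passing to the limit in \eqref{split} along the subsequence, we get $E_u\ge m_*\Ve(x_0)$.

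Let $r=d(\cdot,x_0)$ and $D(t)=\int_Mr^2\rho$. Testing \eqref{nls} with $\I r^2u$ gives, for almost every small $t$,
\[
|\dot D|=4\Big|\int_Mr\,\nabla r\cdot j\Big|\le4D^{1/2}\Big(\int_M\frac{|j|^2}\rho\Big)^{1/2}\le CD^{1/2}.
\]
Thus $D^{1/2}$ is Lipschitz continuous. Since $D(s_n)\to0$, we conclude that $D(t)\le Ct^2$.

Finally take a smooth vector field $\zeta$ on $M$ with $\zeta(x_0)=0$ and $\Div\zeta(x_0)=1$. Then $|\zeta|+|1-\Div\zeta|\le Cr$, and an integration by parts gives
\[
m_*\le\int_M\rho\,\Div\zeta+C\int_Mr\rho\le CD^{1/2}\big(\|\nabla u\|+1\big)\le Ct\big(\|\nabla u\|+1\big).
\]
Hence $\|\nabla u(t)\|\ge c/t$ for small $t$.
\end{proof}

\end{document}
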